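# Global Solutions and Wall-Driven Diffusion for the 3D Vlasov–Maxwell System with Diffuse Reflection

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove global existence and uniqueness of regular solutions to the two-species relativistic Vlasov–Maxwell system in a three-dimensional half-space under gravity, when the wall is a perfect conductor that diffusely re-emits every incident particle. Such solutions were previously known only for a short time. The plasma is initially dilute, but no symmetry or neutrality is required, and the total mass and the ambient vertical magnetic field may be arbitrarily large. We also determine the long-time behavior. Each species converges to a barometric profile times a two-dimensional heat kernel, and the field is asymptotic to an explicit vertical electric field of order $t^{-1}$. The proof extends the light-cone argument of Jang and Kim to an interaction region that spreads diffusively, and combines it with a renewal analysis of the flux at the wall.

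## 1. Introduction

A basic question in the theory of collisionless plasmas is whether the Vlasov–Maxwell system has unique global solutions ***in the presence of a reflecting wall***. In the whole space, Glassey–Strauss [8, 9] proved a continuation criterion and global regularity for small data, and a recent preprint [17] treats large data for one species. With a conducting wall, Guo [10] constructed global weak solutions, and he showed that the wall can destroy regularity [12]. Cao–Kim [4] constructed unique locally Lipschitz solutions in a half-space under gravity, for inflow, diffuse and specular boundary conditions, on a short time interval.

Jang–Kim [13] then obtained global solutions and $t^{-1}$ decay for the *inflow* problem, following work on the Vlasov–Poisson system by Kim [16] and Jin–Kim [15]. There a particle that reaches the wall is removed. (An evaporation–condensation law is mentioned in passing in [13], and [15] allows a small reflected fraction.) For a wall that returns every particle, Jin–Kim [14] proved mixing for the linear Vlasov equation under gravity, and Dong–Guo–Yastrzhembskiy [6] proved stability in the presence of Landau collisions. To our knowledge, global well-posedness of the collisionless three-dimensional system with such a wall has remained open, even for small data. We settle it for dilute data in the diffuse reflection problem of [4].

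Let $\Omega=\{x=(x_\parallel,x_3):x_3>0\}$, $v^0_\pm=\sqrt{m_\pm^2+|v|^2}$ and $\hat v_\pm=v/v^0_\pm$, with $m_\pm>0$. The system is
$$
\partial_tf_\pm+\hat v_\pm\cdot\nabla_xf_\pm+\mathcal F_\pm\cdot\nabla_vf_\pm=0,\qquad
\mathcal F_\pm=\pm\big(E+\hat v_\pm\times(B+be_3)\big)-g_\pm e_3, \tag{1.1}
$$
$$
\partial_tE-\nabla\times B=-4\pi j,\quad \partial_tB+\nabla\times E=0,\quad \nabla\cdot E=4\pi\rho,\quad\nabla\cdot B=0, \tag{1.2}
$$
where $\rho=\int(f_+-f_-)\,dv$ and $j=\int(\hat v_+f_+-\hat v_-f_-)\,dv$. The constants $g_\pm>0$ are the net downward forces due to gravity and any ambient vertical electric field. The constant $b\in\mathbb R$ is the ambient magnetic field. At the wall,
$$
E_1=E_2=B_3=0, \tag{1.3}
$$
$$
f_\pm(t,x_\parallel,0,v)=\psi_\pm(v^0_\pm)J_\pm(t,x_\parallel)\ \text{ for }v_3>0,\qquad
J_\pm=\int_{v_3<0}f_\pm(t,x_\parallel,0,v)\,|\hat v_{\pm,3}|\,dv. \tag{1.4}
$$
The emission laws $\psi_\pm\ge0$ are $C^1$, and for some $\beta>0$,
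$$
\psi_\pm(s)+|\psi_\pm'(s)|\le Ce^{-\beta s},\qquad \int_{v_3>0}\psi_\pm(v^0_\pm)\,\hat v_{\pm,3}\,dv=1 .
$$
This includes the Jüttner and Gaussian laws at any temperature. The normalization makes the mass of each species constant in time.

**Overview of the Results and Main Ideas.** The key idea of [13] is that a source localized in space produces, after integration over the backward light cone, a field that decays in time. In [13] the source stays exponentially localized in a fixed region. In our problem no particle is lost, and the plasma spreads along the wall over distances of order $\sqrt t$. We show that the light-cone mechanism survives at this scale if it is applied to the *time and tangential derivatives* of the distribution. The additional decay of these derivatives comes from the random re-emission at the wall.

**Informal Statement of Global Solvability.** *Regular compatible data of mass of order $M$, spread over a horizontal distance $L\ge1$, generate a unique global solution if $M\log(1+L)/L$ is small. The fields and their first derivatives are $O(t^{-1})$.*

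**Informal Statement of the Asymptotics.** *With explicit constants $c_\pm\ge 0$ and $D_\pm>0$,*
$$
f_\pm(t,x,v)\sim\frac{c_\pm}{t}\,e^{-|x_\parallel|^2/(4D_\pm t)}\,\psi_\pm(v^0_\pm+g_\pm x_3)\qquad\text{as }t\to\infty .
$$

## 2. Main Theorems, Difficulties and Strategy

### 2.1. Heuristic Description of the Proof

A particle performs a random walk along the wall, each step being one flight. We therefore expect a layer of radius $\sqrt t$, bounded thickness and density $t^{-1}$. For such a layer, the radiation term in the Glassey–Strauss formula is bounded only by
$$
\int_{|y_\parallel|\lesssim\sqrt t}\frac{t^{-1}}{|x-y|}\,dy_\parallel\approx t^{-1/2}.
$$
A force of this size could move the plasma as far as diffusion does, so this bound does not close.

The derivatives $\nabla_{t,x_\parallel}f$ should be of size $t^{-3/2}$, and the same integral then gives $t^{-1}$. We use this gain twice. Retarded potentials bound the field by these derivatives and by a term whose kernel is integrable over horizontal planes. The Glassey–Strauss formula for the differentiated system bounds the time and tangential derivatives of the field by the same quantities. Normal derivatives are then recovered from the Maxwell equations, as in [13].

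It remains to prove the $t^{-3/2}$ bound in a field that is only Lipschitz and whose decay is not integrable. The flux $J$ solves a renewal equation in space-time. The field moves the landing point of each flight but does not change the number of particles that land. Its effect on $J$ therefore involves a derivative of the renewal kernel, and this supplies the missing decay.

### 2.2. Main Theorem 1: Global Solvability

We drop the index $\pm$ when a statement applies to each species. Write $W=(E,B)$, $|W|=|E|+|B|$, and
$$
\mathcal E=v^0+gx_3,\qquad \alpha=\min\{1,|v_3|+\sqrt{x_3}\},\qquad P_a(y)=\frac{a}{2\pi(a^2+|y|^2)^{3/2}}\quad(y\in\mathbb R^2).
$$
The Poisson kernels satisfy $\int P_a=1$ and $P_a*P_{a'}=P_{a+a'}$. Given $L\ge1$, set for $t\in\mathbb R$
$$
\langle t\rangle=1+|t|,\quad \lambda=(L^2+|t|)^{1/2},\quad \theta=\lambda^{-1}\langle t\rangle^{-1/2},\quad p(t,y)=P_{\lambda(t)}(y),\quad p_1=\langle t\rangle^{-1/2}p .
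$$

We assume that $0\le f^{\rm in}\in C^1(\bar\Omega\times\mathbb R^3)$ satisfies (1.4) and
$$
|f^{\rm in}|+|\nabla_{x,v}f^{\rm in}|\le MP_L(x_\parallel)e^{-\beta\mathcal E}. \tag{2.1}
$$
We assume that $W^{\rm in}\in C^2(\bar\Omega)$ satisfies the two Gauss laws and
$$
\sum_{n\le2}|\nabla^nW^{\rm in}|\le Mw^{\rm in},\qquad w^{\rm in}(x)=P_L(x_\parallel)(1+|x_3|)^{-2}+(L+|x|)^{-3}. \tag{2.2}
$$
Finally, both $W^{\rm in}$ and $\dot W^{\rm in}:=(\nabla\times B^{\rm in}-4\pi j^{\rm in},-\nabla\times E^{\rm in})$ are assumed to satisfy (1.3).

A *solution* on $[0,T]$ consists of a bounded Lipschitz field $W$ and continuous functions $f_\pm$ on $[0,T]\times\bar\Omega\times\mathbb R^3$, with $(v^0)^4f$ bounded. We require that $f$ be constant along characteristics, that (1.2) hold almost everywhere, and that the initial and boundary conditions hold.

**Theorem 2.1 (Global Solvability).** *There are $\varepsilon_0,C>0$, depending only on $m_\pm,g_\pm,b,\beta,\psi_\pm$, with the following property. If the data satisfy the assumptions above and*
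$$
M\log(1+L)\le\varepsilon_0L, \tag{2.3}
$$
*then (1.1)–(1.4) has a unique global solution. The distributions are nonnegative, their masses are conserved, and*
$$
|f|+|\nabla_vf|+\alpha|\partial_{x_3}f|+\langle t\rangle^{1/2}|\nabla_{t,x_\parallel}f|\le CM\,p(t,x_\parallel)\,e^{-\beta\mathcal E/4}, \tag{2.4}
$$
$$
|W|+|\nabla_{t,x}W|\le CM\theta(t). \tag{2.5}
$$

**Remark 2.2.** Any total masses $N_\pm$ are allowed. Take $f^{\rm in}_\pm=N_\pm L^{-2}\chi(x_\parallel/L)h_\pm(x_3,v)$, where $\chi,h_\pm$ are smooth compactly supported probability densities and $h_\pm$ vanish near $x_3=0$. Take $B^{\rm in}=0$ and $E^{\rm in}=-4\pi e_3\int_{x_3}^\infty\rho^{\rm in}dx_3'$. The assumptions hold with $M$ a fixed multiple of $N_++N_-$, so (2.3) holds for large $L$.

### 2.3. Main Theorem 2: Diffusive Asymptotics

For each species let $N=\iint f^{\rm in}dx\,dv$ and
$$
\bar\tau=\int_{v_3>0}\frac{2v_3}{g}\,\psi(v^0)\hat v_3\,dv,\qquad
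D=\frac1{\bar\tau}\int_{v_3>0}\frac{|v_\parallel|^2}{b^2}\sin^2\!\Big(\frac bg\operatorname{artanh}\hat v_3\Big)\psi(v^0)\hat v_3\,dv. \tag{2.6}
$$
For $b=0$ the second formula is understood as a limit. Define
$$
H(t,y)=\frac{e^{-|y|^2/(4Dt)}}{4\pi Dt}\mathbf 1_{t>0},\qquad f^\infty=\frac N{\bar\tau}H(t,x_\parallel)\,\psi(\mathcal E),\qquad \rho^\infty=\int(f_+^\infty-f_-^\infty)\,dv .
$$
An integration by parts in $v_3$ gives $\iint\psi(\mathcal E)\,dx_3dv=\bar\tau$, so $f^\infty$ has mass $N$.

**Theorem 2.3 (Diffusive Asymptotics).** *For the solution of Theorem 2.1 and $t\ge2$,*
$$
|f-f^\infty|\le C\,\frac{\log t}{\sqrt t}\,P_{\sqrt t}(x_\parallel)\,e^{-\beta\mathcal E/8}. \tag{2.7}
$$
*In particular $\|f-f^\infty\|_{L^1_{x,v}}\le Ct^{-1/2}\log t$. Moreover, for $|x|\le t/2$,*
$$
\Big|E(t,x)+4\pi e_3\int_{x_3}^\infty\rho^\infty(t,x_\parallel,x_3')\,dx_3'\Big|+|B(t,x)|\le C\,\frac{(\log t)^2}{t^{3/2}}. \tag{2.8}
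$$
*Here $C$ may also depend on $M$ and $L$.*

**Notation.** Before Section 7, constants in $\lesssim$ depend only on $m_\pm,g_\pm,b,\beta,\psi_\pm$. We write $z=(t,y)\in\mathbb R\times\mathbb R^2$, and $\partial$ denotes one of $\partial_t,\partial_{x_1},\partial_{x_2}$. We also use
$$
\ell=\log(1+\lambda),\qquad p_2=\ell\langle t\rangle^{-1}p,\qquad
\omega_n=\big(\mathbf 1_{t\ge0}+\langle t\rangle^{-1}\mathbf 1_{t<0}\big)\langle t\rangle^{-n/2}P_{\langle t\rangle^{1/2}}(y).
$$
A positive continuous weight $w$ is *tempered* if $w(z)\le C_*(1+|z-z'|)^{10}w(z')$. We fix the absolute constant $C_*$ so that $p,p_1,p_2,\theta,\theta p,\langle t\rangle^{-4}P_L$ and $\omega_0,\omega_1,\omega_2$ are tempered for every $L\ge1$. Positive linear combinations of tempered weights are tempered. We often use
$$
P_a\le\max\{a/a',(a'/a)^2\}P_{a'},\qquad \theta p=p_1/\lambda,\qquad \lambda^{-2}\le\theta\le\min\{L^{-1},\langle t\rangle^{-1}\}. \tag{2.9}
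$$

## 3. Characteristics of the Wave and Transport Operators

### 3.1. Field Representation by Images

Let $\mathcal D=\partial_t+\hat v\cdot\nabla_x$. Consider functions $u_\pm$, extended by zero to $t<0$ and to $x_3<0$, which satisfy in distributions
$$
\mathcal Du=\nabla_v\cdot\mathbf a+h\,\delta(x_3)+u^{\rm in}\delta(t),\qquad\int h\,dv=0. \tag{3.1}
$$
Here $\mathbf a,h,u^{\rm in}$ are also extended by zero, and all four functions are bounded by a multiple of $e^{-cv^0}$. A continuous solution of (1.1) and (1.4) with such a bound satisfies (3.1) with $\mathbf a=-\mathcal Ff$ and $h=\hat v_3f|_{x_3=0}$.

Let $W_0$ be Lipschitz and satisfy (1.3) and the Gauss laws for the charge of $u^{\rm in}$. Extend the sources and $W_0$ across the wall so that $\rho,j_\parallel,E_\parallel,B_3$ are odd in $x_3$ and $j_3,E_3,B_\parallel$ are even. The extended $W_0$ is Lipschitz, and the extended sources satisfy the continuity equation by (3.1). Let $\mathcal M(u,W_0)$ be the resulting solution of (1.2) in $\mathbb R^3$. It has the same parities. Any Lipschitz solution of (1.2)–(1.3) with these sources and data coincides with it, by reflection and uniqueness in the whole space.

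Put $r=|x-y|$, $\bar x=(x_\parallel,-x_3)$, $[u]=\sum_\pm\int(v^0)^4|u_\pm|\,dv$, and
$$
I^{\rm in}(t,x)=t^{-2}\int_{r=t}\big(|W_0|+t|\nabla W_0|+t[u^{\rm in}]\big)(y)\,dS_y .
$$

**Lemma 3.1.** *Let $(E,B)=\mathcal M(u,W_0)$. In the following bounds the right side is summed over the two points $x$ and $\bar x$, and integrands are evaluated at time $t-r$. Almost everywhere,*
$$
|(E,B)|\lesssim I^{\rm in}+\int_{r<t}\Big(\frac{[u]}{r^2}+\frac{[\mathbf a]}r\Big)dy+\int_{r<t,\,y_3=0}\frac{[h]}r\,dy_\parallel. \tag{3.2}
$$
*If $u$ is Lipschitz in $(t,x_\parallel)$ for $t\ge0$, with $[\nabla_{t,x_\parallel}u]$ bounded and $u(0)=u^{\rm in}$, then also*
$$
|(E,B)|\lesssim I^{\rm in}+\int_{r<t}\Big(\frac{[\nabla_{t,x_\parallel}u]}r+\frac{|x_3-y_3|}{r^3}[u]\Big)dy, \tag{3.3}
$$
*and, with the extended sources,*
$$
\Big|(E,B)(t,x)-\int_{r<t}\frac{\big(\rho\,(x-y),\ j\times(x-y)\big)}{r^3}\,dy\Big|\lesssim I^{\rm in}+\int_{r<t}\frac{[\partial_tu]}r\,dy. \tag{3.4}
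$$

*Proof.* After extension by zero to $t<0$,
$$
\Box E=-4\pi(\nabla\rho+\partial_tj)+E_0\delta'(t)+\nabla\times B_0\,\delta(t),\qquad
\Box B=4\pi\nabla\times j+B_0\delta'(t)-\nabla\times E_0\,\delta(t).
$$
Convolve with $Y=(2\pi)^{-1}\delta(t^2-|x|^2)\mathbf 1_{t>0}$. Kirchhoff's formula bounds the terms containing $W_0$ by $I^{\rm in}$. The other terms are linear combinations of
$$
\int\phi(v)\,(\partial_\mu Y*u)\,dv,\qquad \phi\in\{1,\hat v_1,\hat v_2,\hat v_3\},\quad 0\le\mu\le3,\quad\partial_0=\partial_t,
$$
evaluated at $x$ or $\bar x$.

We use the Glassey–Strauss decomposition [8] in the form given in [3]. With $\kappa_0=t/(t-\hat v\cdot x)$ and $\kappa_i=-x_i/(t-\hat v\cdot x)$,
$$
\partial_\mu Y=\mathcal D(\kappa_\mu Y)-(\mathcal D\kappa_\mu)Y. \tag{3.5}
$$
Away from the origin this is the chain rule. Both sides are homogeneous of degree $-3$ in $\mathbb R^4$, so they cannot differ by a distribution supported at the origin. On the cone, $|\kappa_\mu|+|\nabla_v\kappa_\mu|+|x||\mathcal D\kappa_\mu|\lesssim(v^0)^4$. Inserting (3.1) and integrating by parts in $v$ gives (3.2).

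For (3.3), move the derivative onto $u$ when $\mu\le2$. When $\mu=3$, use (3.5) with $\hat v$ replaced by $0$, which reads
$$
\partial_iY=-\partial_t\Big(\frac{x_i}{|x|}Y\Big)-\frac{x_i}{|x|^2}Y .
$$
The jump of $u$ at $t=0$ contributes to $I^{\rm in}$. Using the last identity for all three $i$ gives (3.4). ∎

### 3.2. Light-Cone Estimates for a Spreading Layer

The next lemma is the version of the mechanism of [13] that we need.

**Lemma 3.2.** *Uniformly in $t>0$, $x\in\mathbb R^3$ and the height $y_3$,*
$$
\int_{r<t}\frac{p_1(t-r,y_\parallel)}r\,dy_\parallel\lesssim\theta(t), \tag{3.6}
$$
$$
\int_{r<t}\frac{|x_3-y_3|}{r^3}\,p(t-r,y_\parallel)\,dy_\parallel\lesssim\lambda(t)^{-2}. \tag{3.7}
$$
*Moreover,*
$$
\frac{1+t}{t^2}\int_{r=t}w^{\rm in}\,dS\lesssim\lambda(t)^{-2}. \tag{3.8}
$$
*If $t\ge2$ and $|x|\le t/2$, the left side of (3.8) is at most $C_Lt^{-2}$.*

*Proof.* On a horizontal plane, $dy_\parallel=r\,dr\,d\vartheta$, where $\vartheta$ is the polar angle about $x_\parallel$.

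For $r\le t/2$ we have $p_1(t-r,\cdot)\lesssim p_1(t,\cdot)$. Also $\int P_\lambda(y_\parallel)|x_\parallel-y_\parallel|^{-1}dy_\parallel\lesssim\lambda^{-1}$ by scaling. This part of (3.6) is thus $O(\theta)$. For $r>t/2$ put $s=t-r$ and use
$$
p_1(s,\cdot)\le\langle s\rangle^{-1/2}L^{-2},\qquad p_1(s,\cdot)\le\big(\langle s\rangle^{-1/2}+L^{-1}\big)P_L .
$$
If $t\le1$, the first bound gives $O(L^{-2})$. If $t\ge L^2$, the second gives $O(t^{-1})$. Otherwise use the first for $s<L^2/t$ and the second for $s\ge L^2/t$. This gives a multiple of
$$
L^{-2}(L^2/t)^{1/2}+t^{-1}(L^2/t)^{-1/2}=2L^{-1}t^{-1/2}.
$$
Each case is $O(\theta)$.

In (3.7), for $r\le\lambda(t)^2/2$ use $p(t-r,\cdot)\lesssim\lambda(t)^{-2}$ and $\int|x_3-y_3|r^{-3}dy_\parallel\le2\pi$. For larger $r$, the kernel is at most $4\lambda(t)^{-4}$ and $p(t-r,\cdot)\le\lambda(t)P_L$.

Estimate (3.8) is clear for $t\le1$. On the sphere $dS=t\,dy_3\,d\vartheta$, so $\int w^{\rm in}dS\lesssim tL^{-2}$. On the other hand, each line parallel to a coordinate axis meets the sphere at most twice. At such a point, $w^{\rm in}$ is bounded by the integral of $|\nabla w^{\rm in}|$ along the half-line on which $|y|$ increases. Summing over the three axes gives
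$$
\int_{r=t}w^{\rm in}\,dS\le6\int_{|y|\ge|t-|x||}|\nabla w^{\rm in}|\,dy .
$$
The right side is $O(1)$, which proves (3.8). It is at most $C_L/t$ when $|x|\le t/2$. ∎

### 3.3. Relativistic Trajectories

Fix $\eta=\min_\pm\{1,g_\pm/16,\beta g_\pm/128\}$. A field is *admissible* if it is Lipschitz and $|W|\le\eta$. We extend fields outside their time interval by keeping them constant in time. Since $be_3$ exerts no vertical force, the characteristics $(X,V)$ of an admissible field satisfy
$$
-\tfrac32g\le\dot V_3\le-\tfrac12g,\qquad\Big|\frac d{ds}\mathcal E(X,V)\Big|\le\eta. \tag{3.9}
$$
Let $\tau$ be the forward or backward exit time from $(t,x,v)$, and write $\mathcal E=\mathcal E(x,v)$. The first estimate below is as in [13, 15, 16]. The second plays the role of the velocity lemmas of [4, 11].

**Lemma 3.3.** *We have $\tau\le8\mathcal E/g$, and the energy stays in $[\mathcal E/2,2\mathcal E]$ during the flight. If $a$ is the value of $|V_3|$ at the exit, then*
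$$
\tau+|v_3|+\sqrt{x_3}\lesssim\mathcal E^{1/2}a. \tag{3.10}
$$

*Proof.* Reversing time and momentum preserves (3.9), so we consider forward flights. After a time $s<\tau$ we have $gs/2-\mathcal E\le|V_3|\le\mathcal E+\eta s$. This gives the first two claims.

The descent lasts at most $2a/g$, at vertical speed at most $a/m$. Hence the maximal height is $O(a^2)$, which bounds $x_3$. If $v_3\le0$, then $|v_3|\le a$ and we are done. Otherwise, an ascent of duration $\tau_1$ gains height at least $g\tau_1^2/(8\mathcal E)$. Thus $\tau_1\lesssim\mathcal E^{1/2}a$, and $v_3\le3g\tau_1/2$. ∎

**Lemma 3.4.** *Let $W,W'$ be admissible, with $\operatorname{Lip}W\le\eta$. Consider their flights, in the same time direction, from $(t,x,v)$ and $(t,x',v')$, where $|x-x'|+|v-v'|\le1$. Let $d$ be the supremum of $\|W(s)-W'(s)\|_\infty$ over the common flight times, and let $\alpha_*=\min\{\alpha(x,v),\alpha(x',v')\}$. Then $|\tau-\tau'|$, and the distance between the trajectories at common times, are bounded by*
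$$
Ce^{\beta\mathcal E/8}\Big(d+|v-v'|+\min\big\{|x-x'|/\alpha_*,\,|x-x'|^{1/2}\big\}\Big). \tag{3.11}
$$

*Proof.* Again we consider forward flights, and $s$ denotes elapsed time. Since $|\hat V-\hat V'|\le2|V-V'|/V^0$, the quantity $\Delta=|X-X'|+|V-V'|$ satisfies
$$
\dot\Delta\le(\eta+C/V^0)\Delta+d .
$$
Using $V_3$ as the variable of integration gives $\int ds/V^0\lesssim\log(2+\mathcal E)$. By Gronwall's inequality,
$$
\Delta\le\Delta_*:=C\mathcal E^Ce^{\beta\mathcal E/16}(d+|x-x'|+|v-v'|),\qquad |X-X'|(s)\le|x-x'|+C\Delta_*s .
$$

The rest of the argument is symmetric in the two flights, so suppose $\tau\le\tau'$. At time $\tau$ we have $X_3'\le|x-x'|+C\Delta_*\tau$ and $V_3'\le-a+\Delta_*$. During a further time $2\Delta_*/g$, the second particle rises by at most $C\Delta_*^2$, and afterwards $V_3'\le-a$. If $\sigma=\tau'-\tau-2\Delta_*/g$ is positive, then (3.9) gives
$$
a\sigma+\sigma^2\lesssim\mathcal E\big(|x-x'|+\Delta_*\tau+\Delta_*^2\big).
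$$
Considering the largest term on the right and using (3.10), we obtain
$$
\sigma\lesssim\mathcal E^{3/2}\big(\Delta_*+\min\{|x-x'|/\alpha_*,|x-x'|^{1/2}\}\big).
$$
This proves (3.11). ∎

### 3.4. Weighted Estimates along Trajectories

Let $A=KM$, where $K\ge1$ will be fixed in Section 6. No implicit constant depends on $K$. Assume $A/L\le\eta/2$, and let
$$
\mathcal X=\big\{W\text{ Lipschitz on }[0,\infty)\times\bar\Omega:\ W(0)=W^{\rm in},\ |W|+|\nabla_{t,x}W|\le A\theta(t)\big\}.
$$
Denote the backward exit time by $\tau_{\mathbf b}$, the exit momentum by $v_{\mathbf b}$, and the time and horizontal position of the exit by $z_{\mathbf b}$.

Suppose that $f_0(y,0,v)=\psi(v^0)J(0,y)$ for $v_3\ge0$. The solution of (1.1) with initial value $f_0$ and prescribed inflow $\psi J$ is
$$
\mathcal T^W(f_0,J)=\mathbf 1_{t\le\tau_{\mathbf b}}f_0(X(0),V(0))+\mathbf 1_{t>\tau_{\mathbf b}}\psi(v_{\mathbf b}^0)J(z_{\mathbf b}).
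$$

**Lemma 3.5.** *Let $W\in\mathcal X$, and let $w,w'$ be tempered with $w(0,\cdot)\lesssim w'(0,\cdot)$. Suppose that, for one choice of $\partial$,*
$$
|f_0|+|\nabla f_0|\le w(0,x_\parallel)e^{-\beta\mathcal E},\qquad|J|+|\nabla J|\le w,\qquad|\partial J|\le w' .
$$
*Then $f=\mathcal T^W(f_0,J)$ is continuous, and*
$$
|f|+|\nabla_vf|+\alpha|\partial_{x_3}f|\lesssim we^{-\beta\mathcal E/4},\qquad|\partial f|\lesssim(w'+A\theta w)e^{-\beta\mathcal E/4}. \tag{3.12}
$$
*The bounds on $f$ and $\partial f$ also hold on the wall. For any admissible $\widetilde W$,*
$$
|f-\mathcal T^{\widetilde W}(f_0,J)|\lesssim we^{-\beta\mathcal E/4}\sup_{0\le s\le t}\|W(s)-\widetilde W(s)\|_\infty. \tag{3.13}
$$

*Proof.* The value of $f$ is the value of the data at the end point $\zeta=(s,X(s),V(s))$, where $s=\max\{0,t-\tau_{\mathbf b}\}$. This point lies in $\{s=0\}\cup\{x_3=0,v_3\ge0\}$. Its energy is at least $\mathcal E/2$, and its time and position are within $C\mathcal E$ of $(t,x)$. Hence the data and their gradient are $O(\mathcal E^{10}e^{-\beta\mathcal E/2}w(t,x_\parallel))$ near $\zeta$.

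Two points of this set can be joined inside it by at most two segments of comparable total length, and the data agree on the corner. Therefore the data at two of the end points under consideration differ by at most
$$
C\mathcal E^{10}e^{-\beta\mathcal E/2}w(t,x_\parallel)|\zeta-\zeta'|. \tag{3.14}
$$
For $|\zeta-\zeta'|\ge1$ this follows by bounding the two values separately. Velocities and forces are bounded, so (3.11) also bounds $|\zeta-\zeta'|$. This proves (3.13), the first part of (3.12), and continuity in $(x,v)$.

Now translate $(t,x_\parallel)$ by a small vector $\mathbf h$ in the direction of $\partial$. The new trajectory is the translate of a trajectory of $W(\cdot+\mathbf h)$ through the original point. Lemma 3.4 applies with $d\lesssim\mathcal E^{10}A\theta(t)|\mathbf h|$.

If both end points are on the wall, then $\zeta'=\zeta+\mathbf h+O(e^{\beta\mathcal E/8}d)$. We estimate the shift by $\mathbf h$ using $w'$, and the remainder using $w$. If one end point is at time zero, then $t\lesssim\mathcal E$, so $w\lesssim\mathcal E^{20}w'$ at $(t,x_\parallel)$. In that case (3.14) suffices, because $|\zeta-\zeta'|\lesssim|\mathbf h|+e^{\beta\mathcal E/8}d$. All powers of $\mathcal E$ are absorbed by the exponential. These are pointwise bounds on difference quotients, so they hold on the wall too. ∎

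## 4. Construction of the Wall Flux

Renewal equations are an established tool for diffuse reflection; see Aoki–Golse [1]. In our setting the flux $\varphi$ leaving the wall returns after one flight as
$$
\mathcal K^W\varphi(z)=\int_{v_3<0}\varphi(z_{\mathbf b})\,\psi(v_{\mathbf b}^0)\,|\hat v_3|\,dv .
$$
The characteristic vector field is divergence free. By Liouville's theorem, the flight map therefore preserves $|\hat v_3|\,dv\,dz$. (For Lipschitz fields, mollify and use Lemma 3.4.) If $z_{\mathbf f}^W(z,v)$ denotes the forward landing time and position, it follows that
$$
\int\Theta\,\mathcal K^W\varphi\,dz=\int\varphi(z)\int_{v_3>0}\Theta\big(z_{\mathbf f}^W(z,v)\big)\psi(v^0)\hat v_3\,dv\,dz \tag{4.1}
$$
whenever the integrals converge absolutely.

### 4.1. The Renewal Kernel

For $v_3<0$ write $\Gamma^W(v)=z-z_{\mathbf b}$. Identifying $\mathbb R^2$ with $\mathbb C$ and integrating the characteristics with $W=0$, we find
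$$
\Gamma^0(v)=\Big(\frac{2|v_3|}g,\ v_\parallel\int_0^{(2/g)\operatorname{artanh}|\hat v_3|}e^{\pm ibs}\,ds\Big). \tag{4.2}
$$
Thus $\mathcal K^0\varphi=k*\varphi$, where $k$ is the image of the probability measure $\psi(v^0)|\hat v_3|\,dv$ under $\Gamma^0$.

The map $\Gamma^0$ is real analytic, and its Jacobian is nonzero for $v_\parallel=0$ and small $|v_3|$. Its Jacobian is therefore nonzero almost everywhere, and $k\in L^1(\mathbb R^3)$. Furthermore, $k$ is radial in $y$, is supported in $|y|\le t$, and has finite moments of all orders. By (2.6), $\int tk=\bar\tau$ and $\int|y|^2k=4D\bar\tau>0$.

**Lemma 4.1.** *The measure $U=\sum_{n\ge0}k^{*n}$ equals $R+G$, where $\int(1+|z|)^{10}d|R|<\infty$ and $G$ is smooth. For $n=0,1,2$,*
$$
|\nabla^n(G-H/\bar\tau)|\lesssim(1+|t|+|y|^2)^{-2-n/2}\quad\text{if }|t|+|y|^2\ge1. \tag{4.3}
$$
*Consequently, on all of $\mathbb R^3$,*
$$
|\nabla^nG|\lesssim\omega_n,\qquad|\partial_tG|\lesssim\langle t\rangle^{-1}P_{\langle t\rangle^{1/2}}(y). \tag{4.4}
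$$

*Proof.* Let $(\sigma,\xi)$ be the variables dual to $(t,y)$, and set
$$
\nu=|\sigma|^{1/2}+|\xi|,\qquad q=1-\hat k,\qquad q_0=\bar\tau(i\sigma+D|\xi|^2).
$$
Since $k\in L^1$, we have $\operatorname{Re}q>0$ away from the origin and $q\to1$ at infinity.

Say that a symbol has order $n$ if its derivatives $\partial_\sigma^a\partial_\xi^c$ are $O(\nu^{n-2a-|c|})$ near the origin. Since $q$ is smooth and even in $\xi$, Taylor's formula shows that $q-q_0$ has order $4$. Hence $|q|\approx\nu^2$ near the origin, $1/q$ is locally integrable, and $1/q-1/q_0$ has order $0$.

For $0<s<1$ we have $|q|\le2|1-s\hat k|$. Letting $s\uparrow1$ in $\sum s^nk^{*n}$, we conclude by dominated convergence that $U$ is a locally finite measure with $\hat U=1/q$.

Choose $\chi\in C_c^\infty$ equal to $1$ near the origin. Choose a smooth $\chi_1\ge0$ supported in $\{\chi=1\}$, with $\chi_1(0)>0$. Set
$$
\hat G=\frac\chi q,\qquad\hat R=\frac{1-\chi}q=\frac{1-\chi}{q+\chi_1}.
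$$
Wiener's lemma for polynomial weights [7] states that an element of the convolution algebra $\mathbb C\delta\oplus L^1((1+|z|)^{10}dz)$ is invertible if its Fourier transform is bounded away from zero. It applies to $q+\chi_1$ and gives the claim about $R$.

Decompose $\chi(1/q-1/q_0)$ into pieces with $\nu\approx2^{-l}$ and integrate by parts. With $\varrho=(1+|t|+|y|^2)^{1/2}$, the $n$-th derivatives of its inverse transform are bounded by a multiple of
$$
\sum_{l\ge0}2^{-l(4+n)}(1+2^{-l}\varrho)^{-8}\lesssim\varrho^{-4-n}.
$$
Finally, $1/q_0$ is the transform of $H/\bar\tau$. The symbol $(1-\chi)/q_0$, multiplied by any polynomial, has integrable derivatives of all sufficiently high orders. Its inverse transform therefore decays rapidly away from the origin, together with its derivatives. This proves (4.3), and the Gaussian bounds for $H$ give (4.4). ∎

### 4.2. The Effect of the Field on One Flight

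Set $Q=\mathcal K^W-\mathcal K^0$.

**Lemma 4.2.** *For every $\gamma>0$ there is $\delta>0$, independent of $A$ and $L$, such that the following holds for $W\in\mathcal X$, $A/L\le\delta$, and tempered $w$.*

*(a) If $\varphi$ is continuous and $|\varphi|\le w$, then $|Q\varphi|\le\gamma w$.*

*Suppose next that $\varphi$ vanishes for $t\le0$ and that $|\varphi|+|\nabla\varphi|\le p$. Then for $t\ge0$, with constants independent of $\gamma$:*

*(b) If $|\partial\varphi|\le w$, then $|\partial Q\varphi|\lesssim\gamma w+A\theta p$.*

*(c) We have $|G*Q\varphi|\lesssim A\ell\lambda^{-1}p$ and $|\nabla G*Q\varphi|\lesssim A\ell\theta p$.*

*Proof.* (a) The integrands of $\mathcal K^W\varphi(z)$ and $\mathcal K^0\varphi(z)$ are bounded by $Cw(z)(v^0)^{10}e^{-\beta v^0/2}$. Choose finitely many disjoint closed balls in $\{v_3<0\}$ such that $\Gamma^0$ is bi-Lipschitz on each and their complement contributes at most $\gamma w(z)/2$. This choice does not depend on $W$, $z$ or $w$.

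On each ball, $v_{\mathbf b}^0=v^0+O(\delta)$, so $\psi(v^0_{\mathbf b})$ may be replaced by $\psi(v^0)$ at a cost $O(\delta)w(z)$. Moreover, $\Gamma^W-\Gamma^0=O(\delta)$ in $W^{1,\infty}$ on the ball. Indeed, for smooth $W$ the trajectories and the coefficients of their variational equations differ by $O(\delta)$ from those for $W=0$. The exit is uniformly transversal by (3.10), so the implicit function theorem applies. Mollification gives the Lipschitz case.

Thus $\Gamma^W=\Xi\circ\Gamma^0$ on the ball, where $\Xi-\mathrm{id}$ extends to $\mathbb R^3$ with $W^{1,\infty}$ norm $O(\delta)$. The image of a fixed density $k_0\in L^1$ under $\Xi$ is $(k_0/\det\nabla\Xi)\circ\Xi^{-1}$. It tends to $k_0$ in $L^1$ as $\delta\to0$, uniformly over such maps. This is clear for $k_0\in C_c$ and follows in general by density.

Apply this to the part of $k$ coming from the ball. Since $|\varphi(z-\cdot)|\le Cw(z)$ on the bounded set involved, (a) follows for small $\delta$.

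(b) Let a subscript $\mathbf h$ denote translation. Since $\mathcal K^0$ commutes with translations,
$$
(Q\varphi)_{\mathbf h}-Q\varphi=Q(\varphi_{\mathbf h}-\varphi)+(\mathcal K^{W_{\mathbf h}}-\mathcal K^W)\varphi_{\mathbf h}.
$$
The first term is $O(\gamma|\mathbf h|w)$ by (a). The second is $O(A\theta p|\mathbf h|)$, by Lemma 3.4 with $d\lesssim(v^0)^{10}A\theta|\mathbf h|$.

(c) For $n=1,2$, apply (4.1) with $\Theta=\nabla^{n-1}G(z-\cdot)$. The integrals converge absolutely, since $G$ and $\nabla G$ are $O(|t|^{-2})$ as $t\to-\infty$. For a flight starting at time $s\ge0$, Lemma 3.4 gives $|z_{\mathbf f}^W-z_{\mathbf f}^0|\lesssim A\theta(s)e^{\beta v^0/8}$. The mean value theorem and (4.4) yield
$$
|\nabla^{n-1}G*Q\varphi|\lesssim A\,\omega_n*(\theta p\mathbf 1_{t\ge0}).
$$

The convolution in $y$ produces the Poisson kernel of scale $\langle t-s\rangle^{1/2}+\lambda(s)$. This scale is comparable to $\lambda(t)$ for $0\le s\le t$, and to $\lambda(s)$ for $s\ge t$. Since $\theta(s)p(s,y)$ decreases in $s\geq 0$, we obtain
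$$
\omega_n*(\theta p\mathbf 1_{t\ge0})\lesssim p(t,y)\Big(\theta(t)+\int_0^t\langle t-s\rangle^{-n/2}\theta(s)\,ds\Big).
$$
Split the integral at $t/2$ and use $\int_0^t\theta\lesssim\ell\langle t\rangle\theta(t)$. The bracket is $O(\ell/\lambda)$ for $n=1$ and $O(\ell\theta)$ for $n=2$. ∎

### 4.3. Solution of the Flux Equation

**Proposition 4.3.** *There is $\delta_0>0$ with the following property. If $A\log(1+L)\le\delta_0L$ and $W\in\mathcal X$, then the linear problem (1.1), (1.4) with datum $f^{\rm in}$ has a continuous solution $f[W]$. It satisfies (2.4), and $|J|\lesssim Mp$, $|\nabla J|\lesssim Mp_1$.*

*Proof.* Let $J^{\rm in}$ be the outgoing flux of $f^{\rm in}$. Put $J^a=e^{-t}J^{\rm in}$ and $f^a=\mathcal T^W(f^{\rm in},J^a)$, and define
$$
S=\int_{v_3<0}f^a|_{x_3=0}\,|\hat v_3|\,dv-J^a .
$$
Then $S(0,\cdot)=0$, and we extend $S$ by zero to $t<0$. Apply Lemma 3.5 with $w=w'=CM\langle t\rangle^{-4}P_L$. It shows in particular that $f^a(t)\to0$ in $L^1$. Together with the mass balance for $f^a$, this gives
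$$
|S|+|\nabla S|\lesssim M\langle t\rangle^{-4}P_L,\qquad\int S\,dz=N. \tag{4.5}
$$
The function $\mathcal T^W(f^{\rm in},J^a+\varphi)$ satisfies (1.4) if $\varphi$ vanishes for $t\le0$ and $\varphi=S+\mathcal K^W\varphi$. Since $U$ inverts $1-\mathcal K^0$ on such functions, it suffices to solve
$$
\varphi=U*S+U*Q\varphi. \tag{4.6}
$$

We work in the Banach space of Lipschitz functions vanishing for $t\le0$, with norm $\|\varphi\|=\|\varphi/p\|_\infty+\|\nabla\varphi/p_1\|_\infty$. Both $Q$ and convolution with $U$ preserve the support condition.

By (4.5) and (2.9), $R*S$ and its gradient are $O(M\langle t\rangle^{-3}p)$. By (4.4), the functions $G*S$, $\nabla G*S$ and $\partial_tG*S$ are bounded, with $n=0,1,2$ respectively, by
$$
CM\int_0^\infty\langle s\rangle^{-4}\langle t-s\rangle^{-n/2}p(t-s,y)\,ds\lesssim M\langle t\rangle^{-n/2}p(t,y). \tag{4.7}
$$
Here we used $p(t-s,y)\le\langle s\rangle p(t,y)$ and $\langle t\rangle\le\langle s\rangle\langle t-s\rangle$. Thus $\|U*S\|\lesssim M$.

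Convolution with $R$ preserves tempered bounds, and $\ell/\lambda$ decreases in $\lambda$. Lemma 4.2 therefore gives
$$
\|U*Q\varphi\|\le C\Big(\gamma+\frac{A\log(1+L)}L\Big)\|\varphi\| .
$$
Choose first $\gamma$ and then $\delta_0$ so that this factor is at most $1/2$. We also take $\gamma$ small enough that the term $\gamma w$ in Lemma 4.2(b) contributes at most $w/2$ after convolution with $R$.

Then (4.6) has a solution with $\|\varphi\|\lesssim M$, which gives the bounds on $J=J^a+\varphi$. Lemma 3.5 with $w=CMp$ and $w'=CMp_1$ gives (2.4), because $A\theta p\le p_1$. ∎

## 5. Decay and Regularity of the Electromagnetic Fields

**Proposition 5.1.** *Under the assumptions of Proposition 4.3, the field $\Phi(W)=\mathcal M(f[W],W^{\rm in})$ is Lipschitz and satisfies (1.3). Moreover,*
$$
|\Phi(W)|+|\nabla_{t,x}\Phi(W)|\le C_1M\theta(t),
$$
*where $C_1$ is independent of $K$, $M$ and $L$.*

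*Proof.* Let $f=f[W]$. By (2.4), for some $c>0$,
$$
[f]\lesssim Mpe^{-cx_3},\qquad[\partial f]\lesssim Mp_1e^{-cx_3}.
$$
Insert these bounds in (3.3), apply Lemma 3.2 at each height, and integrate in $y_3$. This gives $|\Phi(W)|\lesssim M\theta$.

*Time and tangential derivatives.* Differentiating (3.1) shows that $u=\partial f$ satisfies (3.1) with
$$
\mathbf a=-\mathcal F\,\partial f\mp(\partial E+\hat v\times\partial B)f,\qquad h=\hat v_3\,\partial f|_{x_3=0},
$$
where $(E,B)=W$. For a tangential derivative, the initial values are $u^{\rm in}=\partial f^{\rm in}$ and $W_0=\partial W^{\rm in}$. For $\partial_t$ they are
$$
u^{\rm in}=-\hat v\cdot\nabla_xf^{\rm in}-\mathcal F(0)\cdot\nabla_vf^{\rm in},\qquad W_0=\dot W^{\rm in}.
$$
In the latter case, the terms $f^{\rm in}\delta'(t)$ and $\hat v_3f^{\rm in}\delta(x_3)\delta(t)$ appear on both sides and cancel, since $f$ is continuous at the corner.

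In each case $W_0$ satisfies (1.3) and the Gauss laws, and $\partial\Phi(W)=\mathcal M(u,W_0)$. We have
$$
|W_0|+|\nabla W_0|+[u^{\rm in}]\lesssim Mw^{\rm in},\qquad[h]\lesssim Mp_1,\qquad[\mathbf a]\lesssim M(p_1+A\theta p)e^{-cx_3}\lesssim Mp_1e^{-cx_3}.
$$
In (3.2), the part of $\int[u]r^{-2}dy$ with $r<1$ is $O(M\lambda^{-2})$. All other terms are $O(M\theta)$ by (3.6) and (3.8).

*Normal derivatives.* Now write $\Phi(W)=(E,B)$. The Maxwell equations in $\mathbb R^3$ give
$$
\begin{aligned}
\partial_3E_1&=\partial_1E_3-\partial_tB_2,&\partial_3B_1&=\partial_1B_3+\partial_tE_2+4\pi j_2,\\
\partial_3E_2&=\partial_2E_3+\partial_tB_1,&\partial_3B_2&=\partial_2B_3-\partial_tE_1-4\pi j_1,\\
\partial_3E_3&=4\pi\rho-\nabla_\parallel\cdot E_\parallel,&\partial_3B_3&=-\nabla_\parallel\cdot B_\parallel .
\end{aligned}
$$
Since $|\rho|+|j|\lesssim M\lambda^{-2}$, these derivatives are $O(M\theta)$. In particular the field is Lipschitz across the wall. Its odd components therefore vanish there, which is (1.3). ∎

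## 6. Global Existence

Fix $K\ge C_1$ so large that $W^{(0)}=e^{-t}W^{\rm in}$ belongs to $\mathcal X$, and set $\varepsilon_0=\delta_0/K$. Under (2.3), Proposition 5.1 shows that $\Phi$ maps $\mathcal X$ into itself.

### 6.1. Convergence of the Iteration

**Lemma 6.1.** *Let $W\in\mathcal X$, and let $\widetilde W$ be admissible on $[0,T]$. Let $\tilde f$ be a continuous solution of (1.1), (1.4) in the field $\widetilde W$, with datum $f^{\rm in}$ and bounded flux $\tilde J$. Set $d(t)=\sup_{0\le s\le t}\|W(s)-\widetilde W(s)\|_\infty$. Then $\tilde f\ge0$, and for $t\le T$,*
$$
|f[W]-\tilde f|\le C_Td(t)e^{-\beta\mathcal E/4},\qquad
\big\|\big(\Phi(W)-\mathcal M(\tilde f,W^{\rm in})\big)(t)\big\|_\infty\le C_T\int_0^td(s)\,ds. \tag{6.1}
$$

*Proof.* By (3.9), a flight from the wall that lands with momentum $v$ lasts at least $2|v_3|/(3g)$. Consequently $|\varphi|\le e^{nt}$ implies
$$
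|\mathcal K^{\widetilde W}\varphi|\le Ce^{nt}\int e^{-2n|v_3|/(3g)}e^{-\beta v^0/2}\,dv\le\tfrac12e^{nt}
$$
for large $n$. Thus $1-\mathcal K^{\widetilde W}$ is inverted by its Neumann series on bounded Borel functions on $[0,t]\times\mathbb R^2$, extended by zero to negative times. The inverse is positive and has norm at most $2e^{nT}$.

The function $(1-\mathcal K^{\widetilde W})\tilde J$ is the flux arriving directly from $f^{\rm in}\ge0$. Hence $\tilde J\ge0$ and $\tilde f\ge0$.

Write $f=f[W]$. The function $(1-\mathcal K^{\widetilde W})(\tilde J-J)$ is the outgoing flux of $\mathcal T^{\widetilde W}(f^{\rm in},J)-f$. By (3.13), it follows that $|\tilde J-J|\le C_Td(t)$. The first part of (6.1) then follows from (3.13) and Lemma 3.3.

Finally, $u=f-\tilde f$ satisfies (3.1) with zero initial value and
$$
\mathbf a=-\widetilde{\mathcal F}u-(\mathcal F-\widetilde{\mathcal F})f,\qquad h=\hat v_3u|_{x_3=0}.
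$$
Thus $[u]+[\mathbf a]+[h]\le C_Td$. Using polar coordinates in (3.2) gives the second part of (6.1). ∎

*Proof of Theorem 2.1: existence.* Define $W^{(l+1)}=\Phi(W^{(l)})$. Iterating (6.1) gives
$$
\sup_{t\le T}\|W^{(l+1)}(t)-W^{(l)}(t)\|_\infty\le\eta\,\frac{(C_TT)^l}{l!}.
$$
The iterates therefore converge, uniformly on each $[0,T]\times\bar\Omega$, to some $W\in\mathcal X$. By (6.1), $\Phi(W)=W$. Hence $(f[W],W)$ is a global solution, and Propositions 4.3 and 5.1 give (2.4) and (2.5).

### 6.2. Uniqueness and Non-Negativity

Non-negativity is part of Lemma 6.1. Conservation of mass follows by integrating (3.1).

Let $(\tilde f,\widetilde W)$ be another solution on $[0,T]$ with the same data. Let $[0,T_*]$ be the maximal subinterval on which $|\widetilde W|\le\eta$. There $\tilde f=\mathcal T^{\widetilde W}(f^{\rm in},\tilde J)$ with $\tilde J$ bounded. So $\tilde f$ decays exponentially in $v$, and $\widetilde W=\mathcal M(\tilde f,W^{\rm in})$.

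Lemma 6.1 and Gronwall's inequality show that the two solutions coincide on $[0,T_*]$. Thus $|\widetilde W(T_*)|\le\eta/2$. Since $\widetilde W$ is Lipschitz, this forces $T_*=T$. The proof of Theorem 2.1 is complete. ∎

## 7. Long-Time Asymptotics

We now prove Theorem 2.3. Constants may depend on $M$ and $L$. In particular $\theta\approx\langle t\rangle^{-1}$, and $p\approx P_{\sqrt t}$ for $t\ge2$.

### 7.1. Asymptotics of the Distributions

Let $t\ge2$. By (4.6),
$$
J=G*S+G*Q\varphi+R*Q\varphi+R*S+J^a .
$$
Lemma 3.4 with $W'=0$ and the bounds on $\varphi$ give $|Q\varphi|\lesssim\theta p$. So the last three terms are $O(t^{-1}p)$. The second term is $O(t^{-1/2}(\log t)\,p)$ by Lemma 4.2(c). For the first, (4.5) gives
$$
G*S(z)-NG(z)=\int S(z')\big(G(z-z')-G(z)\big)\,dz',\qquad z'=(s,y').
$$

On $\{s\le t/2,\ |y'|\le\sqrt t\}$, the difference is $O(|z'|t^{-1/2}p(z))$ by (4.4). The integral of $|z'||S|$ over this set is $O(\log t)$.

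On the complement, $\int|S|\lesssim t^{-1/2}$, which controls the term with $G(z)$. For the term with $G(z-z')$, we argue as in (4.7). The part $s>t/2$ is $O(t^{-2}p)$. The part $|y'|>\sqrt t$ is $O(t^{-1/2}p)$, because $P_L\lesssim t^{-1/2}P_{\sqrt t}$ there.

Together with (4.3), these estimates prove
$$
|J-NH/\bar\tau|\lesssim t^{-1/2}(\log t)\,p. \tag{7.1}
$$

If $\mathcal E\le gt/16$, then $\tau_{\mathbf b}\le t/2$ and $f=\psi(v_{\mathbf b}^0)J(z_{\mathbf b})$. In this case
$$
|v_{\mathbf b}^0-\mathcal E|\lesssim\mathcal E/t,\qquad|J(z_{\mathbf b})-J(t,x_\parallel)|\lesssim\mathcal E^{11}p_1(t,x_\parallel),
$$
and (2.7) follows from (7.1). If $\mathcal E>gt/16$, then (2.7) follows from $f+f^\infty\lesssim pe^{-\beta\mathcal E/4}$.

### 7.2. Improved Decay of the Time Derivative

Differentiating (4.6) gives
$$
\partial_t\varphi=\partial_t(U*S)+\partial_tG*Q\varphi+R*\partial_tQ\varphi .
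$$
The first two terms are $O(p_2)$, by (4.7) and Lemma 4.2(c). By Lemma 4.2(b) and the choice of $\gamma$, any tempered bound $|\partial_t\varphi|\le w$ therefore improves to
$$
|\partial_t\varphi|\le\tfrac12w+Cp_2 .
$$
Starting from $w=Cp_1$ and iterating, we find $|\partial_t\varphi|\lesssim p_2$. Lemma 3.5 with $w'=Cp_2$ then yields
$$
|\partial_tf|\lesssim p_2\,e^{-\beta\mathcal E/4}. \tag{7.2}
$$

### 7.3. Asymptotics of the Fields

Let $t\ge2$ and $|x|\le t/2$, and apply (3.4). The initial terms are $O(t^{-2})$ by Lemma 3.2.

For $r>3t/4$ we have $|y|\ge t/4$, and all integrands are $O(t^{-1}P_L(y_\parallel)e^{-c|y_3|})$. This region contributes $O(t^{-2})$. The same is true of the integral of $|\rho^\infty(t,y)|r^{-2}$ over $r>3t/4$, where $\rho^\infty$ is extended oddly.

For $r\le3t/4$, the retarded time is comparable to $t$. By (7.2), both the remaining error in (3.4) and the error made by replacing $t-r$ with $t$ in $(\rho,j)$ are bounded by
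$$
C\,\frac{\log t}t\int\frac{P_{\sqrt t}(y_\parallel)e^{-c|y_3|}}r\,dy\lesssim t^{-3/2}\log t .
$$
Next replace $f(t)$ with $f^\infty(t)$. By (2.7), the error is at most
$$
Ct^{-3/2}\log t\int_{r<t}e^{-c|y_3|}r^{-2}\,dy\lesssim t^{-3/2}(\log t)^2 .
$$
The current of $f^\infty$ vanishes. Thus, up to the error in (2.8), we have $B=0$ and $E=-\nabla\phi$, where $\phi$ is the Dirichlet potential of $\rho^\infty(t)$ in $\Omega$.

Taking the Fourier transform in $x_\parallel$,
$$
\hat\phi(\xi,x_3)=4\pi\int_0^\infty\mathcal G\,\hat\rho^\infty(t,\xi,y_3)\,dy_3,\qquad
\mathcal G=\frac{e^{-|\xi||x_3-y_3|}-e^{-|\xi|(x_3+y_3)}}{2|\xi|}.
$$
We have
$$
|\xi|\mathcal G\le|\xi|y_3,\qquad|\partial_{x_3}\mathcal G-\mathbf 1_{y_3>x_3}|\le|\xi|y_3,\qquad|\hat\rho^\infty|\lesssim e^{-ct|\xi|^2-cy_3}.
$$
Since $\int|\xi|e^{-ct|\xi|^2}d\xi\lesssim t^{-3/2}$, it follows that
$$
\nabla\phi=4\pi e_3\int_{x_3}^\infty\rho^\infty\,dx_3'+O(t^{-3/2}).
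$$
This proves (2.8) and completes the proof of Theorem 2.3. ∎

## 8. Discussion of the Physical Consequences

By (2.8), the electric field at the wall satisfies
$$
\lim_{t\to\infty}t\,E_3(t,\sqrt t\,y,0)=\frac{N_-}{D_-}e^{-|y|^2/(4D_-)}-\frac{N_+}{D_+}e^{-|y|^2/(4D_+)}.
$$
For a nonzero plasma, this limit vanishes identically only if $N_+=N_-$ and $D_+=D_-$. In every other case the rate $t^{-1}$ for the field in (2.5) is attained. In particular, a neutral plasma with $D_+\ne D_-$ separates its charges at leading order.

Each species spreads with its own coefficient, because the image charges screen the horizontal field. This resembles the short-circuit effect of conducting walls described by Simon [18]. Formula (2.6) also gives $D_\pm=O(b^{-2})$ in a strong ambient field.

Diffusion caused by wall collisions has long been known as a scaling limit of linear models; see Babovsky [2] and Degond–Mancini [5]. Theorem 2.3 obtains it as the long-time behavior of the self-consistent electromagnetic system. The proof uses the diluteness condition (2.3) and an emission law that is independent of position. It does not cover dense plasmas, variable wall temperature, or specular reflection.
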